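\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\mer}{\mathrm{mer}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\res}{res}

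\title{Topological recursion and quantized symplectic transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the symplectic transformations under which topological recursion is covariant. To the initial data of generalized topological recursion on a compact curve we attach a quantized formal neighbourhood of the curve. Two recursions are related by a local formula of the $x-y$ swap type if and only if these neighbourhoods are isomorphic. Unless the curve is hyperelliptic, this happens if and only if the differentials have the same periods. The $x-y$ duality and the KP integrability in genus zero are special cases. A classical symplectomorphism is not enough: for curves on K3 and abelian surfaces the free energy $F_2$ depends on the foliation, even modulo constants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

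\subsection{Known cases of symplectic invariance}

The topological recursion of Chekhov, Eynard and Orantin (CEO)~\cite{EO} attaches differentials $\omega^{(g)}_n$ and free energies $F_g$ to a curve $\Sigma$ with two functions $x$ and $y$. It has been expected since~\cite{EO} that the essential part of the output depends only on the position of the curve in the symplectic surface with the form $dx\wedge dy$. The following is known.
\begin{itemize}
\item The changes $(x,y)\mapsto(f(x),\,y/f'(x)+g(x))$ with $f'\neq0$ preserve the CEO differentials. Hence the recursion is defined for a curve in a symplectic surface with a foliation~\cite{KS,CNST}.
\item The swap of $x$ and $y$ acts on the differentials by an explicit formula. Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin proved this in~\cite{xy} and extended it to logarithmic singularities in~\cite{log}. They then introduced generalized topological recursion, for which it holds with arbitrary meromorphic $dx$ and $dy$~\cite[Theorem 3.6]{gTR}. This is the theorem that we extend.
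\item Compositions of swaps and shears give the formulas of symplectic duality~\cite{BDKS,sympl}.
\item The free energies are not strictly invariant~\cite{BS}. Under the swap they change by residues at the singularities of $x$ and $y$~\cite{Hock}.
\end{itemize}
All these results concern compositions of a few elementary transformations. Finding the correct general statement is listed as an open problem in~\cite[Section 5.1]{BCG}. Kontsevich and Soibelman ask whether the quantization given by topological recursion is independent of the foliation~\cite[Question 8.2.4]{KS}.

\subsection{From the \texorpdfstring{$x-y$}{x-y} swap to quantization}

By~\cite{KPxy}, the swap is a formal Gaussian integral acting on the so-called extended differentials. This integral is a series of differential operators on half-forms, and we place it in a group of such series that acts on all systems of differentials. Generalized topological recursion requires the swapped differentials to be holomorphic at each key point. We allow any element of the group in place of the swap. The same elements glue a deformation quantization of a formal symplectic surface containing $\Sigma$.

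The picture of free fermions glued by quantized canonical transformations comes from physics~\cite{ADKMV,DHSV}, as does the description of the recursion by a deformed free boson~\cite{DV}. Our existence proof is a Gaussian average, close to the convolution of~\cite{blob}. The role of coherent cohomology in holomorphic quantization is known from~\cite{BK}.

\subsection{Main results and their limits}

We prove the following, with no restriction on the zeros and poles of $dx$ and $dy$.
\begin{itemize}
\item An element of the group takes one recursion to another exactly when it is an isomorphism of the quantized neighbourhoods. All periods are then preserved. Conversely, on a curve that is not hyperelliptic, equal periods force such an isomorphism to exist (Theorem~\ref{th:main}).
\item Every symplectomorphism along a punctured curve that is meromorphic at the punctures has a quantization which respects the recursion away from the punctures (Theorem~\ref{th:affine}).
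\item Invariance under all classical symplectomorphisms is false (Theorem~\ref{th:K3}). If the quantization in the question of Kontsevich and Soibelman is understood as the function $\exp\sum\hbar^{2g-2}F_g$ up to a constant factor, the answer to that question is negative.
\end{itemize}
By the variational formula~\cite{EO,CNST}, the periods are the derivatives of the $F_g$ in the filling fractions. Thus our positive results concern the free energies modulo additive constants, and we make no claim about these constants.

\subsection{Organization of the paper}

Section~\ref{sec:def} contains the definitions and the main statements. In Section~\ref{sec:action} we construct the group action and solve the recursion. Section~\ref{sec:xy} treats the $x-y$ swap and the compatibility with the known recursions. Symplectic covariance is proved in Section~\ref{sec:cov}, and KP integrability is derived from it in Section~\ref{sec:KP}. Section~\ref{sec:ex} contains examples and counterexamples.

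\subsection{Notation}
\begin{itemize}
\item $\Sigma$ is a compact connected Riemann surface with a symplectic basis of cycles $(\fA_i,\fB_i)$, and $T$ is its tangent bundle.
\item $\nu_i$ are the normalized holomorphic forms and $B$ is the normalized Bergman kernel, so that $\oint_{\fB_i}B=2\pi\sqrt{-1}\,\nu_i$.
\item $\cS(u)=(e^{u/2}-e^{-u/2})/u$. The symbol $[u^r]$ extracts a coefficient, and $d\frac1{dy}$ is the operator $\alpha\mapsto d(\alpha/dy)$.
\item Series in $\hbar$ are formal, and analytic conditions on them are imposed coefficientwise.
\end{itemize}

\section{Topological recursion with gluing data}\label{sec:def}

\subsection{Systems of differentials}

\begin{definition}
A \emph{system} on a connected open subset of $\Sigma$ is a sequence of symmetric $n$-differentials $\omega_n=\delta_{n,2}B+O(\hbar)$, $n\ge1$, such that $\omega_n-\delta_{n,2}B$ is meromorphic with poles only along divisors $z_i=\mathrm{const}$. The system is \emph{holomorphic at $q$} if these differences are holomorphic at $(q,\dots,q)$. It is \emph{topological} if $\omega_n=\sum_{g\ge0}\hbar^{2g-2+n}\omega^{(g)}_n$, with the term $(g,n)=(0,1)$ omitted.
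\end{definition}

A \emph{kernel} is a formal expansion along the diagonal
\[
K=c\,\Delta+\sum_{j\ge0}K_j(z^-)(z^+-z^-)^j\sqrt{dz^+dz^-},\qquad \Delta=\frac{\sqrt{dz^+dz^-}}{z^+-z^-},
\]
with $c$ constant. It is \emph{regular} if $c=0$. The form $\ev K=K_0\,dz$ does not depend on the coordinate $z$. Following~\cite{KPxy}, put
\begin{equation}\label{eq:Omega}
\Omega^\bullet_n=\prod_{i=1}^n\Delta(z_i^+,z_i^-)\cdot\exp\sum_{m\ge1}\frac1{m!}\sum_{i_1,\dots,i_m=1}^n\int_{z^-_{i_1}}^{z^+_{i_1}}\!\!\cdots\int_{z^-_{i_m}}^{z^+_{i_m}}\omega_m,
\end{equation}
where $dz_1dz_2/(z_1-z_2)^2$ is subtracted from $\omega_2$ in the terms with $i_1=i_2$. The connected parts $\Omega_n$ of the $\Omega_n^\bullet$ are the \emph{extended differentials}. They are independent of the coordinate, they are kernels in each pair $z_i^\pm$, and $\ev^{\otimes n}\Omega_n=\omega_n$.

\subsection{Generalized topological recursion}\label{sec:recall}

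Let $dx,dy$ be nonzero meromorphic forms. For $K=k(x^+,x^-)\sqrt{dx^+dx^-}$ set
\[
\bW K=e^{u(\cS(u\hbar\partial_x)-1)y}\,k\bigl(x+\tfrac{u\hbar}2,x-\tfrac{u\hbar}2\bigr)\,dx,\qquad
\sT K=\sum_{r\ge0}\bigl(-d\tfrac1{dy}\bigr)^r[u^r]\,\bW K.
\]
The $x-y$ dual differentials are $\omega^\vee_n=(-1)^n\sT^{\otimes n}\Omega_n$. Expanding the exponential in~\eqref{eq:Omega} gives the sum over graphs in~\cite[Definition 3.1]{gTR}.

A point at which $dx$ and $dy$ have orders $r-1$ and $s-1$ is \emph{special} unless $r=s=1$ or $r+s\le0$. Generalized topological recursion depends on a set $\cP$ of special points, the \emph{key} points. The other special points form the set $\cP^\vee$. We use two facts from~\cite{gTR}.
\begin{itemize}
\item[(R1)] Its differentials form a topological system with poles only in $\cP$ and zero $\fA$-periods, and the $\omega^\vee_n$ are holomorphic at the points of $\cP$ \cite[Definition 2.8, Proposition 2.14, Lemma 3.5]{gTR}.
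\item[(R2)] If $\cP$ consists of simple zeros of $dx$ at which $dy$ is holomorphic and nonzero, it is the CEO recursion \cite[Theorem 2.15]{gTR}.
\end{itemize}
Both facts are local, and remain valid when $dx$ and $dy$ are given only on discs around $\cP$.

\subsection{Local operators}

All differential operators below act on half-forms, and $A^*$ is the formal adjoint of $A$. For a series of operators put $A^\dagger(\hbar)=A^*(-\hbar)$.

\begin{definition}
A \emph{local operator} is a series
\begin{equation}\label{eq:G}
G=\exp\sum_{k\ge1}\hbar^kL_k,\qquad \ord L_k\le k+1,\qquad L_k^*=(-1)^{k+1}L_k .
\end{equation}
Local operators form a group, and $G^\dagger=G^{-1}$. We write $\cG_q$ and $\cG_q^\mer$ for the groups of holomorphic and of meromorphic germs at $q$, and $\cG^\mer(\Sigma)$ for the group of global meromorphic local operators with finitely many poles.
\end{definition}

Operators act on kernels on both sides: $AK=A_{z^+}K$ and $KA=A^*_{z^-}K$. Put $\operatorname{Ad}_GK=GKG^{-1}$ and
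\begin{equation}\label{eq:action}
(G\omega)_n=(\ev\circ\operatorname{Ad}_G)^{\otimes n}\,\Omega_n .
\end{equation}
In each order in $\hbar$ this is an explicit differential polynomial in the $\omega_m$.

\begin{proposition}\label{prop:action}
Formula~\eqref{eq:action} defines an action of meromorphic local operators on systems. The extended differentials of $G\omega$ are $\operatorname{Ad}_G^{\otimes n}\Omega_n$. The action preserves topological systems, and $\cG_q$ preserves the systems holomorphic at $q$.
\end{proposition}

For a half-form $f$ consider the formal Gaussian integral at $z=w$
\begin{equation}\label{eq:Phi}
(\Phi_{x,y}f)(w)=C\sqrt{dy(w)}\int\exp\Bigl(\frac1\hbar\int_w^z(y-y(w))\,dx\Bigr)f(z)\sqrt{dx(z)},
\end{equation}
where the constant $C=C(\hbar)$ is such that $\Phi_{x,y}=1+O(\hbar)$. Its coefficients are differential operators, meromorphic wherever $dx$ and $dy$ are. Put $\hat x=x$ and $\hat y=y+\hbar\partial_x$, where $\partial_x$ is the Lie derivative. The next statement is a form of the integral formula of~\cite{KPxy}. We prove it in the generality that we need.

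\begin{proposition}\label{prop:swap}
For a suitable $C$ the series $\Phi=\Phi_{x,y}$ is a local operator, and
\begin{equation}\label{eq:inter}
\Phi\hat y\Phi^{-1}=y,\qquad \Phi\hat x\Phi^{-1}=x-\hbar\partial_y,\qquad (\Phi\omega)_n=(-1)^n\omega_n^\vee .
\end{equation}
\end{proposition}

\subsection{Definition of the recursion}

\begin{definition}
\emph{Gluing data} consist of elements $G_q\in\cG_q^\mer$, $q\in\Sigma$, all but finitely many of them holomorphic. A \emph{solution} is a system $\omega$ on $\Sigma$ with zero $\fA$-periods such that $G_q\omega$ is holomorphic at $q$ for every $q$.
\end{definition}

By Proposition~\ref{prop:action}, only the cosets $\cG_qG_q$ matter.

\begin{proposition}\label{prop:exist}
Any gluing data have a unique solution. It is topological and has no residues.
\end{proposition}

The \emph{periods} of the solution are the integrals of the $\omega^{(g)}_n$, $2g-2+n>0$, over the cycles $\fB_{i_1}\times\dots\times\fB_{i_n}$.

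\begin{example}\label{ex:gTR}
Take $G_q=\Phi_{x,y}$ for $q\in\cP$ and $G_q=1$ elsewhere. By (R1) and Proposition~\ref{prop:swap}, the solution is generalized topological recursion.
\end{example}

\begin{example}\label{ex:geom}
Let $Z\subset\Sigma$ be finite. Let $\Sigma\setminus Z$ be immersed in a holomorphic symplectic surface $M$ with a foliation $\cF$ that is nonsingular along the curve and tangent to it at finitely many points, to any order. An \emph{adapted chart} is a Darboux chart $(x,y)$ with leaves $x=\mathrm{const}$. The \emph{standard} operator at $q\notin Z$ is $\Phi_{x,y}$ at a point of tangency and $1$ elsewhere. At the points of $Z$ we allow arbitrary $G_q$. We call such data \emph{geometric}.

Example~\ref{ex:gTR} is geometric for a large enough $Z$, with $M$ glued from the charts $(x,y)$ by translations. If $Z=\varnothing$ and the tangencies are simple, then by (R1) and (R2) the solution is the CEO recursion on a foliated surface, as in~\cite{KS,CNST}.
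\end{example}

\subsection{Quantized neighbourhoods and the main theorems}

Let $\cR$ be the sheaf of algebras of series $\sum_{k\ge0}\hbar^kD_k$ with holomorphic $D_k$ and $\ord D_k\le k$. Taking symbols identifies $\cR/\hbar\cR$ with the functions on the formal neighbourhood of the zero section in $T^*\Sigma$. Conjugation by the operator~\eqref{eq:G} acts on these functions by the time one flow $\bar G$ of the Hamiltonian $\sum_k\sigma_{k+1}(L_k)$, where $\sigma_j$ is the symbol of order $j$. We call $\bar G$ the \emph{classical limit} of $G$.

\begin{definition}
The \emph{quantized neighbourhood} of gluing data is the sheaf of algebras $\cA$ with stalks $\cA_q=G_q^{-1}\cR_qG_q$. An \emph{isomorphism} from $\cA$ to $\cA'$ is an element $G\in\cG^\mer(\Sigma)$ such that $G\cA_qG^{-1}=\cA'_q$ for all $q$.
\end{definition}

Thus $\cA$ quantizes a formal symplectic surface containing $\Sigma$. For geometric data this surface is, away from $Z$, the formal neighbourhood of the curve in $M$. The identification is the map
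\[
\iota\colon(z,\eta)\mapsto\bigl(x(z),\,y(z)+\eta/dx\bigr),\qquad \eta\in T_z^*\Sigma,
\]
which depends only on $\cF$. At a point of tangency, \eqref{eq:inter} shows that $\bar\Phi$ replaces $\iota$ by the same map for the chart $(y,-x)$, which is transversal to the curve there. In both cases $\hat x,\hat y\in\cA_q$, and the symbols of these operators are the coordinates on $M$.

\begin{proposition}\label{prop:criterion}
Let $G\in\cG_q^\mer$. Then $G\cA_qG^{-1}=\cA'_q$ if and only if $G'_qGG_q^{-1}\in\cG_q$. If $G'_q$ is standard for a chart $(x',y')$, these conditions are equivalent to
\[
G^{-1}\hat x'G\in\cA_q,\qquad G^{-1}\hat y'G\in\cA_q .
\]
The coset of a standard operator does not depend on the adapted chart.
\end{proposition}

So at a standard point the condition says that the new quantized coordinates are regular functions of the old ones.

\begin{theorem}\label{th:main}
Let $\omega$ and $\omega'$ be the solutions for two sets of gluing data on $\Sigma$, for instance two arbitrary generalized topological recursions.
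\begin{enumerate}
\item An element $G\in\cG^\mer(\Sigma)$ satisfies $G\omega=\omega'$ if and only if it is an isomorphism of the quantized neighbourhoods.
\item If such a $G$ exists, then $\omega$ and $\omega'$ have the same periods.
\item Suppose that $\Sigma$ has genus $0$ or $1$, or is not hyperelliptic. If $\omega$ and $\omega'$ have the same periods, then such a $G$ exists.
\end{enumerate}
\end{theorem}

Part (3) fails for every hyperelliptic curve of genus at least $2$, see Section~\ref{sec:hyper}.

Now consider two sets of geometric data with the same $Z$. Let $\phi$ be a symplectomorphism between the formal neighbourhoods of $\Sigma\setminus Z$ in $M$ and in $M'$, identical on the curve. We call $\phi$ \emph{meromorphic} if the Taylor coefficients of $\iota^{-1}\phi^{-1}\iota'$ along the zero section are meromorphic on $\Sigma$. We say that $G$ \emph{quantizes} $\phi$ if $\bar G=(\iota^{-1}\phi^{-1}\iota')^*$. This means that the symbols of $G^{-1}\hat x'G$ and $G^{-1}\hat y'G$ are $x'\circ\phi$ and $y'\circ\phi$.

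\begin{theorem}\label{th:affine}
If $Z\ne\varnothing$, then every meromorphic $\phi$ has a quantization $G\in\cG^\mer(\Sigma)$ such that $G\omega$ is the solution for $(M',\cF')$ with the operators $G_qG^{-1}$ at the points $q\in Z$.
\end{theorem}

The rule $G_q\mapsto G_qG^{-1}$ generalizes the passage from $\cP$ to $\cP^\vee$. In general its result is neither $1$ nor $\Phi_{x',y'}$. The assumption $Z\neq\varnothing$ cannot be dropped, as the next theorem shows.

\begin{theorem}\label{th:K3}
Let $M$ be a projective K3 or abelian surface. There exist foliations $\cF,\cF'$ on $M$ and a holomorphic family of smooth compact curves $\Sigma_\epsilon\subset M$ with the following properties. For small $\epsilon\ne0$ both foliations are nonsingular along $\Sigma_\epsilon$ and have only simple tangencies with it. For some $j$ and some $c_1,c_2\ne0$ the two CEO recursions satisfy
\[
\oint_{\fB_j}\bigl(\omega^{(1)}_1-\omega'^{(1)}_1\bigr)\sim c_1\epsilon^{-1},\qquad F_2-F_2'\sim c_2\epsilon^{-4},\qquad\epsilon\to0 .
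\]
In particular, for small $\epsilon\neq0$ no local operator takes one recursion to the other.
\end{theorem}

\section{The action of local operators}\label{sec:action}

\subsection{Commutators with kernels}

\begin{lemma}\label{lem:comm}
Let $A$ have order at most $m$, let $f=\sigma_m(A)$, and let $K$ be a kernel. Then $[A,K]$ is regular and $\ev[A,K]=d\beta$, where $\beta$ is a differential polynomial in the coefficients of $A$ and in $c,K_0,\dots,K_{m-1}$, linear in the latter. If the leading term of $K$ is $\kappa\,(z^+-z^-)^{m-1}\sqrt{dz^+dz^-}$, one can take $\beta=m!\,f\kappa$.
\end{lemma}

\begin{proof}
It suffices to take $A=f\partial^m$. Since $[\partial,\Delta]=0$, the kernel $[A,\Delta]=[f,\Delta]\partial^m$ is regular, and its value on the diagonal is $\frac{(-1)^m}{m+1}\,df^{(m)}$. For regular $K$, integration by parts gives
\[
\beta=\sum_{j=0}^{m-1}(-\partial_{z^-})^j\bigl(f(z^-)\,\partial_{z^+}^{m-1-j}K\bigr)\Big|_{z^+=z^-}.
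\]
If $K$ vanishes to order $m-1$, each of the $m$ summands equals $(m-1)!\,f\kappa$.
\end{proof}

For $G=e^L$ we have $\operatorname{Ad}_GK=K+[L,K+\frac12[L,K]+\cdots]$. Hence $\operatorname{Ad}_GK$ is a kernel, and
\begin{equation}\label{eq:exact}
\ev\operatorname{Ad}_GK=\ev K+d(\text{a linear differential expression in }K).
\end{equation}
If a global meromorphic function is used as the coordinate, the primitive here is single-valued and meromorphic.

\subsection{The Fock space}\label{sec:Fock}

Fix a point $q$ and a coordinate $z$ centered at $q$. On $V=\C[p_1,p_2,\dots]$ consider the operators
\[
J(z)=\sum_{k\ge1}\bigl(z^{k-1}p_k+kz^{-k-1}\partial_{p_k}\bigr)dz,\qquad X=\Delta\,{:}\exp\int_{z^-}^{z^+}J\,{:}\;.
\]
Thus $X$ is an operator-valued kernel with $\ev X=J$. For a differential operator $A$ with Laurent coefficients put $\rho(A)=\res_{z=0}\ev\bigl(A(X-\Delta)\bigr)$. By the boson--fermion correspondence~\cite{MJD}, $X$ is the product of the two fermion fields, and $\rho(A)$ is the fermion bilinear that acts on them by $A$ and $-A^*$. That is,
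\begin{equation}\label{eq:BF}
\rho(A)X-X\rho(A)=[A,X].
\end{equation}
If $A$ is holomorphic, then $\rho(A)1=0$, because $(X-\Delta)1$ is a power series.

Let $\ell\in V^*[[\hbar]]$ and $v\in V[[\hbar]]$ satisfy $\ell(v)=1$. We say that $(\ell,v)$ \emph{represents} $\omega$ if the expansions of the $\omega_n$ for $|z_1|\gg\dots\gg|z_n|$ are the connected parts of $\ell(J(z_1)\cdots J(z_n)v)$. Wick's theorem then gives
\begin{equation}\label{eq:Wick}
\Omega_n^\bullet=\ell\bigl(X(z_1^\pm)\cdots X(z_n^\pm)\,v\bigr).
\end{equation}
A system is holomorphic at $q$ exactly when it is represented by a pair $(\ell,1)$. Indeed, in that case the Taylor coefficients of $\omega_n-\delta_{n,2}dz_1dz_2/(z_1-z_2)^2$ are the cumulants of the moments $\ell(p_{k_1}\cdots p_{k_n})$, which can be prescribed freely.

For $G=e^L$, equations~\eqref{eq:BF} and~\eqref{eq:Wick} show that $\operatorname{Ad}_G^{\otimes n}\Omega_n^\bullet$ is given by~\eqref{eq:Wick} for the pair
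\begin{equation}\label{eq:pair}
\bigl(\ell\circ e^{\rho(L)},\;e^{-\rho(L)}v\bigr).
\end{equation}
Applying $\ev^{\otimes n}$, we see that this pair represents $G\omega$.

\begin{proof}[Proof of Proposition~\ref{prop:action}]
Work modulo a fixed power of $\hbar$, and let $q$ be any point at which $G$ and $\omega$ are holomorphic. Then we can take $v=1$, and $e^{-\rho(L)}v=1$. Hence $G\omega$ is holomorphic at $q$. Every diagonal is irreducible and passes through $(q,\dots,q)$, so $(G\omega)_n-\delta_{n,2}B$ has no poles on the diagonals, and $G\omega$ is a system. By~\eqref{eq:Wick}, its extended differentials are $\operatorname{Ad}_G^{\otimes n}\Omega_n$ near $q$, and so everywhere. This implies $G'(G\omega)=(G'G)\omega$.

A system is topological if $\omega_n(-\hbar)=(-1)^n\omega_n(\hbar)$ and $\omega_n=O(\hbar^{n-2})$. The first condition says that $\hbar\mapsto-\hbar$, combined with $z_i^+\leftrightarrow z_i^-$ for all $i$, multiplies $\Omega_n$ by $(-1)^n$. It is preserved because $G^\dagger=G^{-1}$.

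For the second condition, let $\cW_{n-1}$ be the result of applying $\ev$ to all pairs of $\Omega_n$ but one. The family $e^{tL}\omega$ satisfies
\begin{equation}\label{eq:flow}
\partial_t\omega_n=\sum_{i=1}^n\ev\bigl[L,\cW_{n-1}(z_i^\pm;\{z_j\}_{j\ne i})\bigr].
\end{equation}
By~\eqref{eq:Omega}, the coefficient of $(z^+-z^-)^j$ in $\cW_{n-1}$ is a sum of products of at most $j+1$ derivatives of differentials $\omega_m$. Each factor has at least one argument at $z^-$, and the other $n-1$ arguments are distributed among the factors. If $\omega_m=O(\hbar^{m-2})$ for all $m$, this coefficient is therefore $O(\hbar^{n-2-j})$. By Lemma~\ref{lem:comm}, the term $\hbar^kL_k$ involves only $j\le k$. So the right-hand side of~\eqref{eq:flow} is $O(\hbar^{n-2})$. Since $L=O(\hbar)$, solving~\eqref{eq:flow} by iteration preserves the bound.
\end{proof}

\begin{lemma}\label{lem:periods}
Consider closed contours that avoid all poles of $G$, of $\omega$ and of the primitive in~\eqref{eq:exact}.
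\begin{enumerate}
\item If all $\omega_n$ have zero integral over $\gamma$ in one argument, then so do all $(G\omega)_n$.
\item If $\gamma_1,\dots,\gamma_n$ are disjoint, then $\omega_n$ and $(G\omega)_n$ have the same integral over $\gamma_1\times\dots\times\gamma_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:exact}, under an integral over $z_i$ we can replace $\ev\circ\operatorname{Ad}_G$ by $\ev$ in the $i$-th pair. This proves (2). For (1), note that $\ev$ applied to the first pair of $\Omega_n$ gives an expression linear in the forms $\omega_m(z_1,\dots)$, with no other dependence on $z_1$.
\end{proof}

\subsection{Solving the recursion}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Near $q$ a solution is obtained by applying $G_q^{-1}$ to a holomorphic system. So it has no residues, by Lemma~\ref{lem:periods}(1) and analytic continuation in the other arguments.

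\emph{Uniqueness.} Let $\hbar^k$ be the lowest order in which two solutions differ. Since $G_q=1+O(\hbar)$, the difference in this order is holomorphic at $(q,\dots,q)$ for every $q$. Hence it has no pole along any divisor $z_i=q$. Its $\fA$-periods vanish, so it is zero. The same argument shows that data which agree modulo $\hbar^k$ have solutions which agree modulo $\hbar^k$.

\emph{Existence.} We may assume that $G_q=1$ outside a finite set $Y$. For $q\in Y$ choose a local coordinate and a copy $V_q$ of $V$, with variables $p_{q,k}$. Put
\[
v_q=e^{\rho(\log G_q)}1,\qquad v=\prod_{q\in Y}v_q,\qquad \xi_{q,k}(z)=\res_{w=q}w^{-k}B(w,z).
\]
Treat the symbols $J(z)$ and $p_{q,k}$ as centered Gaussian variables with covariances
\[
\langle J(z)J(w)\rangle=B(z,w),\qquad\langle J(z)p_{q,k}\rangle=\xi_{q,k}(z),\qquad\langle p_{q',j}p_{q,k}\rangle=\res_{z=q'}z^{-j}\xi_{q,k}(z).
\]
Let the $\omega_n$ be the connected parts of $\langle J(z_1)\cdots J(z_n)v\rangle/\langle v\rangle$. In each order in $\hbar$, the difference $\omega_n-\delta_{n,2}B$ is a linear combination of products of forms $\xi_{q,k}(z_i)$. So $\omega$ is a system with poles only in $Y$ and zero $\fA$-periods.

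The principal part of $\xi_{q,k}$ at $q$ is $kz^{-k-1}dz$. Hence, by Wick's theorem, $\omega$ is represented at $q$ by $(\ell,v_q)$, where $\ell(a)=\langle a\prod_{q'\ne q}v_{q'}\rangle/\langle v\rangle$. By~\eqref{eq:pair}, $G_q\omega$ is represented by a pair $(\ell',1)$, so it is holomorphic at $q$.

\emph{Topological expansion.} Suppose that the truncation $\eta$ of $\omega$ modulo $\hbar^k$ is topological, and that the power $\hbar^k$ is not allowed in $\omega_n$. Then $[\hbar^k](G_q\eta)_n=0$ by Proposition~\ref{prop:action}. So $[\hbar^k]\omega_n=[\hbar^k](G_q\omega)_n$ is holomorphic at every $q$, and therefore vanishes.
\end{proof}

\section{\texorpdfstring{$x-y$}{x-y} duality and Darboux charts}\label{sec:xy}

\subsection{A normal form}

\begin{lemma}\label{lem:normal}
Let $a,b\in\cR_q$ satisfy $a^\dagger=a$, $b^\dagger=b$ and $[b,a]=\hbar$. Let $a_0,b_0$ be their $\hbar^0$-terms, and assume that $da_0(q)\ne0$. Then there is $H\in\cG_q$ with
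\[
HaH^{-1}=a_0,\qquad HbH^{-1}=b_0+\hbar\partial_{a_0}.
\]
Any other series $1+O(\hbar)$ of meromorphic differential operators with this property differs from $H$ by a scalar factor.
\end{lemma}

\begin{proof}
Suppose that $a=a_0+\hbar^ka_k+O(\hbar^{k+1})$. Since $[\partial_{a_0}^{j+1},a_0]=(j+1)\partial_{a_0}^j$, there is a holomorphic $L_k$ of order at most $k+1$ with $[L_k,a_0]=-a_k$. As $a_k^*=(-1)^ka_k$, the operator $(-1)^{k+1}L_k^*$ solves the same equation, and we replace $L_k$ by the average of the two. Conjugation by $e^{\hbar^kL_k}$ removes $a_k$. Iterating, we achieve $a=a_0$.

Now $b-\hbar\partial_{a_0}$ commutes with $a_0$ and is fixed by $\dagger$, so it is a function $b_0+\sum_{j\ge1}\hbar^{2j}c_j$. Conjugation by $\exp\sum_j\hbar^{2j-1}\int c_j\,da_0$ removes the $c_j$. Finally, an operator that commutes with $a_0$ and $\partial_{a_0}$ is a scalar.
\end{proof}

\subsection{The swap as a local operator}

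\begin{proof}[Proof of Proposition~\ref{prop:swap}]
Integration by parts in~\eqref{eq:Phi} gives $\Phi\hat y=y\Phi$, and differentiation in $w$ gives $\Phi\hat x=(x-\hbar\partial_y)\Phi$. Apply Lemma~\ref{lem:normal} to $(\hat y,-\hat x)$ at a generic point. It shows that $\Phi$ is a scalar multiple of a local operator. Dividing by the square root of the scalar $\Phi\Phi^\dagger$, we make $\Phi$ a local operator.

It remains to show that $\alpha(K)=\ev\operatorname{Ad}_\Phi K-\sT K$ vanishes for every kernel $K$. First let $K$ be regular. Write $\equiv$ for equality modulo differentials of linear differential expressions in $K$. By Lemma~\ref{lem:comm},
\[
\ev(e^{u\hat y}K)\equiv\ev(e^{u\hat y/2}Ke^{u\hat y/2})=e^{uy}\,\bW K ,
\]
where the equality holds because $\hat y=e^{-\int y\,dx/\hbar}\,\hbar\partial_x\,e^{\int y\,dx/\hbar}$. Hence, for any polynomial $h$,
\[
h(y)\ev\operatorname{Ad}_\Phi K=\ev\operatorname{Ad}_\Phi(h(\hat y)K)\equiv\ev(h(\hat y)K)\equiv\sum_{r\ge0}h^{(r)}(y)[u^r]\bW K\equiv h(y)\,\sT K .
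\]
In each order in $\hbar$, the expression $\alpha$ is a linear differential operator in finitely many $K_j$. We have just shown that its adjoint annihilates all polynomials in $y$. So $\alpha=0$ on regular kernels.

Now let $K=\Delta$, taken in the coordinate $x$, and apply this result to the regular kernel $[x,K]$. We have $\bW[x,K]=u\hbar\,\bW K$ and $\operatorname{Ad}_\Phi[x,K]=[x-\hbar\partial_y,\operatorname{Ad}_\Phi K]$. Therefore
\[
dx-\hbar\,d\tfrac1{dy}\,\sT K=dx-\hbar\,d\tfrac1{dy}\,\ev\operatorname{Ad}_\Phi K ,
\]
that is, $\alpha(\Delta)/dy$ is constant. Its coefficient at $\hbar^k$, $k\ge0$, is a universal polynomial in $(\partial_xy)^{\pm1},\partial_x^2y,\dots$. This polynomial is homogeneous of degree $-k-1$, since $\alpha$ is invariant under $(y,\hbar)\mapsto(\lambda y,\lambda\hbar)$. A homogeneous expression of nonzero degree whose total derivative vanishes identically is zero.
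\end{proof}

\subsection{Changes of charts}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Put $H=G'_qGG_q^{-1}$. If $H\in\cG_q$, then $H$ normalizes $\cR_q$, which means that $G\cA_qG^{-1}=\cA'_q$. For standard $G'_q$ this gives the two inclusions, because $\hat x',\hat y'\in\cA'_q$.

Conversely, suppose that $H^{-1}a_0H$ and $H^{-1}(b_0+\hbar\partial_{a_0})H$ lie in $\cR_q$ for some local coordinate $a_0$ and some holomorphic $b_0$. Then $H\in\cG_q$ by Lemma~\ref{lem:normal}. This applies with any $a_0,b_0$ if $H$ normalizes $\cR_q$. It also applies under the two inclusions: take $(a_0,b_0)=(x',y')$ if $G'_q=1$, and $(a_0,b_0)=(y',-x')$ if $G'_q=\Phi_{x',y'}$.

Two adapted charts are related by $x'=f(x)$ and $y'=y/f'(x)+g(x)$. Then
\[
\hat x'=f(\hat x),\qquad\hat y'=\tfrac12\bigl(\hat y\,f'(\hat x)^{-1}+f'(\hat x)^{-1}\hat y\bigr)+g(\hat x).
\]
At a point of tangency, $\Phi h(x)\Phi^{-1}\in\cR_q$ for every holomorphic $h$. Indeed, for polynomial $h$ this follows from~\eqref{eq:inter}, and each coefficient of this operator is a finite combination of derivatives of $h$ with meromorphic coefficients independent of $h$. So $\hat x',\hat y'\in\cA_q$, and the criterion with $G=1$ gives the last claim.
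\end{proof}

\section{Symplectic covariance}\label{sec:cov}

\subsection{The first variation}

\begin{lemma}\label{lem:var}
Suppose that $G'_qG_q^{-1}=1+\hbar^kN_q+O(\hbar^{k+1})$ and $\ord N_q\le m$ for all $q$. Let $f_q=\sigma_m(N_q)$, a meromorphic germ of a section of $T^m$. Then $\omega'-\omega=O(\hbar^k)$, and
\begin{equation}\label{eq:var}
[\hbar^k](\omega'_{m+1}-\omega_{m+1})=m!\sum_q\res_{w=q}f_q(w)\prod_{j=1}^{m+1}B(w,z_j).
\end{equation}
This differential vanishes only if every $f_q$ is holomorphic.
\end{lemma}

\begin{proof}
The first claim was shown in the proof of uniqueness. Let $\delta$ be the left-hand side of~\eqref{eq:var}. The coefficient of $\hbar^k$ in $(G'_q\omega')_{m+1}-(G_q\omega)_{m+1}$ is holomorphic at $q$. It equals $\delta$ plus the right-hand side of~\eqref{eq:flow}, computed for $L=N_q$ and the system $\{\delta_{n,2}B\}$. For this system $\cW_m=\Omega_1\prod_j\int_{z^-}^{z^+}B(\cdot,z_j)$. So, by Lemma~\ref{lem:comm}, the differential
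\[
\delta+m!\sum_{i=1}^{m+1}d_i\Bigl(f_q(z_i)\prod_{j\ne i}B(z_i,z_j)\Bigr)
\]
is holomorphic at $(q,\dots,q)$.

Only the term $i=1$ has a pole along $z_1=q$. Hence the principal part of $\delta$ at $z_1=q$ is that of $-m!\,d_1\bigl(f_q(z_1)\prod_{j>1}B(z_1,z_j)\bigr)$. This holds first for $z_j$ near $q$, and then for all generic $z_j$ by analytic continuation. The principal part is nonzero if $f_q$ has a pole. The right-hand side of~\eqref{eq:var} has the same principal parts in $z_1$, and both sides have zero $\fA$-periods.
\end{proof}

\subsection{Isomorphisms and periods}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $G\in\cG^\mer(\Sigma)$. By Proposition~\ref{prop:action} and Lemma~\ref{lem:periods}(1),
\begin{equation}\label{eq:transport}
G\omega\ \text{ is the solution for the data }\ \{G_qG^{-1}\}.
\end{equation}
If $G$ is an isomorphism, these data define the same cosets as $\{G'_q\}$, by Proposition~\ref{prop:criterion}. So $G\omega=\omega'$. Part (2) follows from Lemma~\ref{lem:periods}(2), since any collection of $\fB$-cycles has disjoint representatives.

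\emph{Proof of (3).} Choose a nonempty finite set $Y$ outside which both sets of data are trivial. We modify the $G_q$, $q\in Y$, by left multiplication by elements of $\cG_q$, and by simultaneous right multiplication by global local operators with poles in $Y$. Neither operation changes the periods.

Suppose that we have achieved $G'_qG_q^{-1}=1+\hbar^kN_q+O(\hbar^{k+1})$ for all $q\in Y$, and that the $N_q$ are not all zero. Let $m$ be the largest of their orders. Since $N_q^*=(-1)^{k+1}N_q$, we have $m\equiv k+1\pmod2$, and also $m\le k+1$. The periods of~\eqref{eq:var} vanish, so
\[
\sum_{q\in Y}\res_q\,f_q\,\nu_{i_1}\cdots\nu_{i_{m+1}}=0\qquad\text{for all }i_1,\dots,i_{m+1}.
\]
The products $\nu_{i_1}\cdots\nu_{i_{m+1}}$ span $H^0(\Sigma,K_\Sigma^{m+1})$. In genus $0$ and $1$ this is obvious, and for non-hyperelliptic curves it is Max Noether's theorem~\cite[Chapter III, \S2]{ACGH}. By Serre duality there is a meromorphic section $f$ of $T^m$, with poles in $Y$, such that all $f_q-f$ are holomorphic.

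Since $\Sigma\setminus Y$ is affine, there is a global operator $N$ of order at most $m$, with poles in $Y$, such that $\sigma_m(N)=f$. Choose also holomorphic germs $N_q^+$ of order at most $m$ with $\sigma_m(N_q^+)=f_q-f$. After symmetrization we may assume that $N^*=(-1)^mN$, and likewise for $N_q^+$. Replace $G_q$ by
\[
e^{\hbar^kN_q^+}\,G_q\,e^{\hbar^kN}.
\]
This replaces $N_q$ by $N_q-N_q^+-N$, which has order less than $m$. After finitely many steps all $N_q$ vanish, and we pass to $k+1$.

The resulting infinite products converge $\hbar$-adically. We obtain $G'_q=H_qG_qG^{-1}$ with $H_q\in\cG_q$ and $G\in\cG^\mer(\Sigma)$, so $G$ is an isomorphism.

\emph{The converse in (1).} By~\eqref{eq:transport} we may assume that $G=1$ and $\omega=\omega'$. We run the same induction, now on an arbitrary curve. By the last claim of Lemma~\ref{lem:var}, all $f_q$ are holomorphic at every step, so we can always take $f=0$ and $N=0$. Hence $G'_q\in\cG_qG_q$.
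\end{proof}

\begin{corollary}
Let $\Sigma\subset M$ be a compact non-hyperelliptic curve of genus at least $3$, and let $\cF,\cF'$ be two foliations as in Example~\ref{ex:geom}, with $Z=\varnothing$. The two recursions have the same periods if and only if the identity map of $M$ is quantized by an isomorphism $\cA\to\cA'$.
\end{corollary}

\begin{proof}
Any isomorphism induces a symplectic automorphism of the formal neighbourhood of $\Sigma$ in $M$, identical on $\Sigma$. The leading term of its Hamiltonian is a holomorphic section of some $T^j$ with $j\ge2$. There are no such nonzero sections, so the automorphism is the identity. Now apply Theorem~\ref{th:main}.
\end{proof}

\subsection{Arbitrary symplectomorphisms}

A formal symplectomorphism of a cotangent bundle that is identical on the zero section is also identical on its normal bundle. So it is unipotent, and it is the time one flow of a unique Hamiltonian $\sum_{j\ge2}h_j$, where $h_j$ is a section of $T^j$. The $h_j$ are differential polynomials in the Taylor coefficients of the map. In particular, every holomorphic germ of such a map is the classical limit of an element of $\cG_q$.

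\begin{proof}[Proof of Theorem~\ref{th:affine}]
Let $Y$ be the union of $Z$ and the points of tangency of both foliations. The Hamiltonian of $\iota^{-1}\phi^{-1}\iota'$ has meromorphic coefficients with poles in $Y$. Since $\Sigma\setminus Y$ is affine, we can lift these coefficients to operators as in the previous proof. This gives a quantization $G$ of $\phi$ with poles in $Y$.

For $q\in Y\setminus Z$ put $H_q=G'_qGG_q^{-1}$. Its classical limit is $\phi^{-1}$, written in two charts transversal to the curve at $q$, so it is holomorphic. Multiplying $G'_q$ on the left by an element of $\cG_q$, we may assume that $\bar H_q=1$.

Suppose that $H_q=1+\hbar^kN_q+O(\hbar^{k+1})$ for all $q\in Y\setminus Z$. Then $\ord N_q\le k$, because $\bar H_q=1$. The curve $\Sigma\setminus Z$ is affine. So there is a global operator $N$ with poles in $Y$, with $\ord N\le k$ and $N^*=(-1)^{k+1}N$, such that $N_q-N$ is holomorphic at each $q\in Y\setminus Z$. Replace $G$ by $Ge^{-\hbar^kN}$ and $G'_q$ by $e^{-\hbar^k(N_q-N)}G'_q$. No classical limit changes, and now $H_q=1+O(\hbar^{k+1})$.

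In the limit, $G$ quantizes $\phi$, and $G_qG^{-1}$ lies in the standard coset for $\cF'$ at every $q\notin Z$. It remains to use~\eqref{eq:transport}.
\end{proof}

\section{KP integrability}\label{sec:KP}

On a rational curve there are no periods, so by Theorem~\ref{th:main} any two recursions are related by a local operator. This extends the KP integrability theorems of~\cite{KPrat} and~\cite[Theorem 6.4]{gTR} to all gluing data. It also gives a factorization of the Baker--Akhiezer kernel.

\begin{theorem}
Let $\Sigma=\C P^1$ with affine coordinate $z$, and let $\omega$ be the solution for any gluing data. There is $G\in\cG^\mer(\Sigma)$ such that the kernel
\[
\bK(z^+,z^-)=G_{z^+}\,(G^{-1})^*_{z^-}\,\frac{\sqrt{dz^+dz^-}}{z^+-z^-}
\]
satisfies $\omega_1=\ev\bK$ and
\[
\omega_n=(-1)^{n-1}\sum_{\sigma}\prod_{i=1}^n\bK(z_i,z_{\sigma(i)}),\qquad n\ge2,
\]
where $\sigma$ runs over the $n$-cycles. In particular, $\omega$ is KP integrable.
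\end{theorem}

\begin{proof}
By Theorem~\ref{th:main}(3), $\omega$ is obtained by applying some $G$ to the solution $\{\delta_{n,2}B\}$ for the trivial data. For the latter, $\Omega^\bullet_n=\det\|\Delta(z_i^+,z_j^-)\|$ by the Cauchy identity. By Proposition~\ref{prop:action}, for $\omega$ we get $\Omega_n^\bullet=\det\|\bK(z_i^+,z_j^-)\|$, and in particular $\Omega_1=\bK$. Taking connected parts and applying $\ev$ gives the formulas. They are equivalent to KP integrability by~\cite{KPxy}, see also~\cite[Theorem 6.3]{gTR}.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The \texorpdfstring{$x-y$}{x-y} swap}

We show that~\cite[Theorem 3.6]{gTR} is the case $G=\Phi_{x,y}$ of Theorem~\ref{th:main}(1). Take the data of Example~\ref{ex:gTR} for $(dx,dy,\cP)$ and for $(dy,-dx,\cP^\vee)$, and put $H_q=G'_qGG_q^{-1}$.
\begin{itemize}
\item For $q\in\cP$ we have $H_q=1$.
\item For $q\in\cP^\vee$ we have $H_q=\Phi_{y,-x}\Phi_{x,y}$. By~\eqref{eq:inter} it commutes with $\hat x$ and $\hat y$, so it is a scalar.
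\item At a non-special point $H_q=\Phi_{x,y}$, which is clearly holomorphic if $r=s=1$. If $r+s\le0$, substitute $z=we^t$ in~\eqref{eq:Phi}. The exponent becomes $w^{r+s}/\hbar$ times a holomorphic function of $(w,t)$ with a nondegenerate critical point at $t=0$. So $\Phi_{x,y}$ is a series in $\hbar w^{-r-s}$ whose coefficients are holomorphic operators in $w\partial_w$.
\end{itemize}
Thus $\Phi_{x,y}$ is an isomorphism, and the differentials $(-1)^n\omega_n^\vee$ solve the recursion for $(dy,-dx,\cP^\vee)$. Changing the sign of $dx$ removes the factor $(-1)^n$.

\subsection{Hyperelliptic curves}\label{sec:hyper}

Let $\Sigma$ be the curve $w^2=P(t)$ of genus at least $2$, with hyperelliptic involution $\sigma$. Given gluing data, define new data by $G'_q(\hbar)=\sigma^*G_{\sigma(q)}(-\hbar)$. Then $\omega'_n=(-1)^n\sigma^*\omega_n$. Since $\sigma$ acts on homology by $-1$, the two solutions have the same periods.

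The symbols $\sigma_2([\hbar]G_q)$ define a class $e\in H^1(\Sigma,T^2)$, which is preserved by isomorphisms and can be prescribed arbitrarily. For the new data this class is $-\sigma^*e$. The holomorphic cubic differential $dt^3/w^2$ is $\sigma$-invariant, so by Serre duality we can choose $e=\sigma^*e\neq0$. Then the two quantized neighbourhoods are not isomorphic.

\subsection{Dependence on the foliation}

\begin{proof}[Proof of Theorem~\ref{th:K3}]
Let $\cF$ be the foliation by the members of a Lefschetz pencil in a very ample system $|L|$. The number of nodal members is $\chi_{\mathrm{top}}(M)+3L^2>0$. Let $o$ be one of the nodes, and let $\cF'$ be the foliation by another Lefschetz pencil, nonsingular at $o$.

Let $\Sigma_0$ be a general curve through $o$ in a sufficiently ample system. It is smooth and avoids the other singular points of both foliations. At $o$ it is transversal to both branches of the node and to $\cF'$. Its other tangencies are simple, since a tangency of higher order at a given point imposes three conditions. Include $\Sigma_0$ in a pencil $\Sigma_\epsilon$ for which $o$ is not a base point. The marking, $B$ and the $\nu_j$ depend holomorphically on $\epsilon$ near $0$. So do all tangencies with $\cF'$, and all tangencies with $\cF$ away from $o$. In particular, the invariants of $\cF'$ are bounded as $\epsilon\to0$.

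\emph{The local model.} By the Morse lemma there are coordinates $u,v$ at $o$ in which the leaves of $\cF$ are $uv=\mathrm{const}$. After rescaling $u$, $v$ and $\epsilon$, the symplectic form is $\mu\,du\wedge dv$ with $\mu(o)=1$, and $\Sigma_\epsilon$ is given by $u+v=2\epsilon$ up to terms of second order. There is one tangency $q_\epsilon$ near $o$. It is simple and lies at $(\epsilon,\epsilon)+O(\epsilon^2)$. An adapted chart at $q_\epsilon$ is
\[
x=-uv,\qquad y=\int_0^{\theta}\mu\,d\theta,\qquad\theta=\tfrac12\log(u/v),
\]
where the integral is taken along the leaves.

Define a coordinate $\zeta$ on $\Sigma_\epsilon$ by $x=x(q_\epsilon)+\zeta^2$. It is defined on a disc of fixed size and depends holomorphically on $\epsilon$. For $|\zeta|\le|\epsilon|/2$ we have $u=\epsilon+\zeta+O(\epsilon^2)$ and $v=\epsilon-\zeta+O(\epsilon^2)$. Hence $y=\operatorname{artanh}(\zeta/\epsilon)+O(\epsilon)$ there. Writing $y=\sum_jy_j\zeta^j$ and using Cauchy's estimates, we get
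\begin{equation}\label{eq:yk}
y_{2k+1}=\epsilon^{-2k-1}\Bigl(\frac1{2k+1}+O(\epsilon)\Bigr).
\end{equation}

\emph{Genus one.} In the CEO recursion, the principal part of $\omega^{(1)}_1$ at $q_\epsilon$ is that of
\[
\frac{B(\zeta,-\zeta)}{(y(\zeta)-y(-\zeta))\,dx}=\Bigl(-\frac1{16y_1\zeta^4}+\Bigl(\frac{y_3}{16y_1^2}-\frac{b}{4y_1}\Bigr)\frac1{\zeta^2}+\cdots\Bigr)d\zeta .
\]
Here $b$ is the constant term of the regular part of $B$, which is bounded. By~\eqref{eq:yk},
\[
\oint_{\fB_j}\omega^{(1)}_1=\frac{2\pi\sqrt{-1}}{48\,\epsilon}\,\frac{\nu_j}{d\zeta}(o)+O(1).
\]
The forms $\nu_j$ have no common zero, which proves the first claim.

\emph{Genus two.} We use Eynard's formula~\cite{Eynard}. It expresses $F_g$ as a sum over stable graphs of genus $g$ whose vertices are labelled by points of tangency. The edges contribute Taylor coefficients of $B$ in the coordinates $\zeta$, and these are bounded. Put $a_k=(2k+1)!!\,y_{2k+1}/y_1$, and give $a_k$ the degree $k$. A vertex of genus $h$ and valency $n$ contributes $y_1^{2-2h-n}$ times a polynomial in the $a_k$ of degree at most $3h-3+n$. For $g=2$, the graph without edges contributes a nonzero universal multiple of
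\begin{equation}\label{eq:F2}
y_1^{-2}\Bigl(-a_3\langle\tau_4\rangle_2+a_1a_2\langle\tau_2\tau_3\rangle_2-\tfrac16a_1^3\langle\tau_2^3\rangle_2\Bigr).
\end{equation}
The three intersection numbers of $\psi$-classes are $\frac1{1152}$, $\frac{29}{5760}$ and $\frac7{240}$.

At $q_\epsilon$ we have $a_k\sim(2k-1)!!\,\epsilon^{-2k}$ by~\eqref{eq:yk}. So a vertex at $q_\epsilon$ is $O(\epsilon^{4-4h-n})$, while all other vertices are bounded. In a genus two graph with edges, the vertices have types $(1,2)$, or $(0,4)$, or there are two of them with types among $(1,1)$ and $(0,3)$. All such graphs therefore contribute $O(\epsilon^{-2})$. On the other hand, at $q_\epsilon$ the expression~\eqref{eq:F2} is asymptotic to
\[
\epsilon^{-4}\Bigl(-\frac{15}{1152}+\frac{3\cdot29}{5760}-\frac{7}{1440}\Bigr)=-\frac{\epsilon^{-4}}{360}.
\]
This proves the second claim. The last assertion of the theorem follows from the first claim and Theorem~\ref{th:main}(2).
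\end{proof}

\end{document}
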